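\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,amsfonts}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\B}{\mathcal B}
\newcommand{\C}{\mathcal C}
\newcommand{\D}{\mathcal D}
\newcommand{\E}{\mathcal E}
\newcommand{\I}{\mathcal I}
\newcommand{\K}{\mathcal K}
\newcommand{\Z}{\mathcal Z}
\newcommand{\Fp}{\mathbb F_p}
\newcommand{\uno}{\mathbf 1}
\newcommand{\id}{\operatorname{id}}
\newcommand{\FPdim}{\operatorname{FPdim}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Rep}{\operatorname{Rep}}
\newcommand{\Ex}{\operatorname{Ex}}
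\newcommand{\Act}{\operatorname{Act}}
\newcommand{\vect}{\operatorname{Vect}}

\begin{document}

\title[Enumeration of fusion categories]{An enumeration theorem for weakly group-theoretical fusion categories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We find the leading term of the logarithm of the number of weakly group-theoretical fusion categories of a given Frobenius-Perron dimension. In particular, there are $p^{m^3/6+O(m^{11/4})}$ fusion categories of dimension $p^m$. We prove the corresponding result for non-degenerate braided categories, and deduce quasi-polynomial bounds for semisimple Hopf algebras.
\end{abstract}

\maketitle

\section{Introduction}

A fusion category is weakly group-theoretical when its Morita class contains a nilpotent fusion category \cite{ENO2}. Its Frobenius-Perron dimension is then an integer. The converse is the subject of \cite[Question 2]{ENO2}, and it holds when the dimension has at most two prime divisors \cite[Theorem 1.6]{ENO2}. Throughout, $k$ is an algebraically closed field of characteristic zero, and ``dimension'' means Frobenius-Perron dimension.

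\medbreak There are finitely many fusion categories of each dimension, by Ocneanu rigidity \cite{ENO}, and finitely many semisimple Hopf algebras of each dimension, by a theorem of \c Stefan \cite{stefan}. Both results come from the absence of deformations, and neither says how many there are. The problem list \cite{AIM} asks for an effective form of Ocneanu rigidity, and for a subexponential bound in terms of the fusion multiplicities.

For finite groups the counting problem has a classical answer. Higman \cite{higman} and Sims \cite{sims} showed that there are $p^{2m^3/27+O(m^{8/3})}$ groups of order $p^m$, and Pyber \cite{pyber} reduced arbitrary orders to prime powers. On the categorical side there are explicit bounds for Hopf $C^*$-algebras \cite{blanchard}, exact counts in small dimension such as \cite{MS}, and a superpolynomial lower bound for modular categories of given rank \cite{BNRW}. We know of no earlier asymptotic formula, even in prime power dimension.

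\medbreak In this paper we solve the counting problem for weakly group-theoretical fusion categories. For a positive integer $n=\prod_p p^{m_p}$, put
$$\lambda(n)=\sum_p m_p,\qquad \Phi(n)=\sum_p m_p^3\log p,$$
$$\varepsilon(n)=\lambda(n)\log n+\sum_p m_p^{11/4}\log p.$$
Logarithms are to base $2$, and all implied constants are absolute. Let $f(n)$ be the number of equivalence classes of weakly group-theoretical fusion categories of dimension $n$. Our main result, Theorem \ref{main}, says that
\begin{equation}\label{intro-main}
\log f(n)=\tfrac16\,\Phi(n)+O(\varepsilon(n)).
\end{equation}
The same formula counts Morita classes, and with $\frac1{48}$ in place of $\frac16$ it counts the non-degenerate braided categories in this class. For $n=p^aq^b$ these statements concern all fusion categories of dimension $n$.

\medbreak The categorical part of the proof uses the method of Natale's Jordan-H\"older theorem \cite{N1}. There, a minimal Tannakian subcategory is mapped to the crossed braided category obtained by de-equivariantizing another one. Either it lands in the neutral component, and the de-equivariantization can be iterated, or it is pointed and spread over a normal subgroup. In Section \ref{etale} we apply this analysis to \'etale algebras, and conclude that Morita classes are too small to affect \eqref{intro-main}. In Section \ref{enumeration} we combine iterated de-equivariantization with Natale's description of the core \cite{N2} and with Pyber's theorem. This reduces the count, one prime at a time, to pairs consisting of a $p$-group and a class in its third cohomology.

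These pairs are counted in Section \ref{pgroups}. Multiplying Sims's bound by the largest order of a third cohomology group only gives the constant $\frac2{27}+\frac16$. We show that the two contributions cannot be large at the same time.

\medbreak Section \ref{consequences} contains applications. Within the weakly group-theoretical class, we answer the question of \cite{AIM} with a quasi-polynomial bound. We also show that the number of semisimple Hopf algebras of dimension $p^m$ is $p^{cm^3+O(m^{11/4})}$ with $\frac18\le c\le\frac16$, so that almost none of them comes from a group by twisting and duality. We do not determine the exact constant for Hopf algebras.

\section{Preliminaries}\label{prels}

Our general references are \cite{ENO} and \cite{DGNO}.

\subsection{Finite groups}\label{groups}
Let $G$ be a group of order $n$. Every subgroup of $G$ can be generated by $\lambda(n)$ elements. Hence $G$ has at most $n^{\lambda(n)}$ subgroups and at most $n^{\lambda(n)}$ automorphisms, and $|Z^1(G,A)|\le |A|^{\lambda(n)}$ for every finite $G$-module $A$.

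In positive degrees, the cohomology of $G$ embeds by restriction into the product of the cohomology groups of its Sylow subgroups, one for each prime. The Schur multiplier of a group of order $p^m$ has order at most $p^{m(m-1)/2}$. Since $\prod_p p^{m_p^2}\le n^{\lambda(n)}$, it follows that $|H^2(G,k^*)|\le n^{\lambda(n)}$.

We shall need the following result, which depends on the classification of finite simple groups. It is trivial when $n$ is a prime power.

\begin{theorem}[Pyber \cite{pyber}; see also \cite{BNV}]\label{pyber}
There is an absolute constant $c$ such that the number of groups of order $n$ whose Sylow subgroups have prescribed isomorphism types is at most $n^{c\max_p m_p}$.
\end{theorem}

\subsection{Tannakian subcategories and crossed braided categories}\label{tannakian}
Let $\B$ be a non-degenerate braided fusion category and let $\E\cong\Rep G$ be a Tannakian subcategory, with M\"uger centralizer $\E'$. The category $\B_G$ of modules over the algebra $k^G\in\E$ is a faithfully graded braided $G$-crossed fusion category, and $\B\cong(\B_G)^G$. Its neutral component $\B_G^0$ is non-degenerate of dimension $\FPdim\B/|G|^2$.

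Write $F:\B\to\B_G$ for the canonical tensor functor. For a simple object $X$, the object $F(X)$ belongs to $\B_G^0$ if $X\in\E'$, and has no component of degree $e$ otherwise. See \cite[Section 4.4]{DGNO}.

De-equivariantization can be performed in stages; see \cite[Lemma 4.3]{N1} and \cite[Proposition 4.30, Lemma 4.32]{DGNO}. The Tannakian subcategories $\Rep Q$ containing $\E$ are the equivariantizations $\K^G$ of the $G$-stable Tannakian subcategories $\K\subseteq\B^0_G$. The inclusion $\E\subseteq\Rep Q$ comes from a surjection $\pi:Q\to G$, and $|Q|=|G|\FPdim\K$. Moreover, $\B_Q^0$ is the de-equivariantization by $\K$ of the centralizer of $\K$ in $\B^0_G$. The functor $\B_Q\to\B_G$ of restriction along $k^G\subseteq k^Q$ intertwines the actions of $x\in Q$ and $\pi(x)$.

\medbreak A \emph{metric group} is a finite abelian group $A$ with a quadratic form $q:A\to k^*$ whose bicharacter $b(x,y)=q(x+y)q(x)^{-1}q(y)^{-1}$ is non-degenerate. Let $\C(A,q)$ be the associated pointed braided category. The isomorphism classes of its braided autoequivalences form the group $O(A,q)$. Its Tannakian subcategories correspond to the \emph{isotropic} subgroups, that is, to the subgroups $L$ with $q|_L=1$.

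If $\B_G^0=\C(A,q)$ and $\K$ corresponds to $L$, then $\B^0_Q=\C(L^\perp/L,q)$, and the restriction functor is given on simple objects by
\begin{equation}\label{restriction}
x+L\longmapsto \bigoplus_{y\in x+L}y .
\end{equation}
In particular, $Q$ acts on $L^\perp/L$ through $\pi$.

\begin{definition}
An action $\rho:G\to O(A,q)$ is \emph{anisotropic} if $A$ has no nonzero $G$-stable isotropic subgroup. We say that $\B$ has \emph{pointed core} if $\B_G^0$ is pointed for some Tannakian subcategory $\Rep G$.
\end{definition}

If $\B$ has pointed core, we may enlarge $\Rep G$ to a maximal Tannakian subcategory. Then $\B_G^0$ is still of the form $\C(A,q)$, and the action of $G$ on $A$ is anisotropic.

Fix once and for all an Ising braided category $\I_0$. It is non-degenerate of dimension $4$ and is generated by one simple object.

\begin{lemma}\label{ising}
Let $\B$ be a non-degenerate weakly group-theoretical braided fusion category. Then $\B$ or $\B\boxtimes\I_0$ has pointed core.
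\end{lemma}

\begin{proof}
Let $\Rep G$ be a maximal Tannakian subcategory of $\B$. By \cite[Theorem 1.1]{N2}, the category $\B_G^0$ is either pointed or of the form $\C(A,q)\boxtimes\I$, with $\I$ an Ising braided category.

Consider the second case, and let $\psi\in\I$ and $\psi_0\in\I_0$ be the nontrivial invertible objects. The object $\psi$ generates the adjoint subcategory of $\B_G^0$, so it is fixed by $G$. Hence $\psi\boxtimes\psi_0$ generates a $G$-stable Tannakian subcategory $\K$ of $(\B\boxtimes\I_0)^0_G=\B_G^0\boxtimes\I_0$. The non-invertible simple objects centralizing $\K$ have dimension $2$ and are fixed by tensoring with $\psi\boxtimes\psi_0$. Each of them splits into two invertible objects upon de-equivariantization by $\K$. Thus $\B\boxtimes\I_0$ has pointed core.
\end{proof}

\subsection{\'Etale algebras}\label{prel-etale}
An algebra $R$ in $\B$ is \emph{\'etale} if it is commutative and separable, and \emph{connected} if $\Hom(\uno,R)\cong k$. Let $R$ be connected \'etale. We use the following facts from \cite[Sections 3 and 4]{DMNO} and \cite[Section 3]{DNO}.
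\begin{itemize}
\item[(a)] The pairing $R\otimes R\to R\to\uno$ is non-degenerate. The category $\B_R^0$ of local $R$-modules is non-degenerate of dimension $\FPdim\B/(\FPdim R)^2$.
\item[(b)] For a fusion subcategory $\K$, the largest subobject $R\cap\K$ of $R$ lying in $\K$ is a connected \'etale subalgebra.
\item[(c)] If $R_1\subseteq R$ is an \'etale subalgebra, then $R$ is a connected \'etale algebra in $\B^0_{R_1}$. The original algebra is recovered by forgetting the module structure.
\item[(d)] The connected \'etale algebras in $\Rep G$ are the algebras $k^{G/H}$. If $\B=\D^G$ for a faithfully graded braided $G$-crossed category $\D$, then the category of local modules over $k^{G/H}$ is $(\bigoplus_{h\in H}\D_h)^H$.
\item[(e)] Up to isomorphism, the connected \'etale algebras in $\C(A,q)$ correspond to the isotropic subgroups $L$. The algebra $\bigoplus_{x\in L}x$ has automorphism group $\Hom(L,k^*)$.
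\item[(f)] For a fusion category $\C$, the indecomposable $\C$-module categories, up to equivalence, correspond bijectively to the connected \'etale algebras of dimension $\FPdim\C$ in $\Z(\C)$, up to isomorphism.
\end{itemize}

\subsection{Crossed extensions of pointed categories}
A \emph{$G$-crossed extension} of $\C(A,q)$ is a faithfully graded braided $G$-crossed fusion category $\D$, together with a braided equivalence $\D_e\cong\C(A,q)$. Equivalences of extensions must respect this identification. An extension induces an action $\rho:G\to O(A,q)$. Let $\Ex(G,\rho)$ be the set of equivalence classes of extensions inducing $\rho$.

By \cite[Theorem 7.12]{ENO3} (see also \cite{DN}), $\Ex(G,\rho)$ is the set of based homotopy classes of maps $BG\to X$ inducing $\rho$ on fundamental groups. Here $X$ is the classifying space of the Picard categorical $2$-group of $\C(A,q)$, whose nontrivial homotopy groups are
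$$\pi_1X=O(A,q),\qquad \pi_2X=A,\qquad\pi_3X=k^*.$$

Let $X_2$ be the second Postnikov stage of $X$, and let $\Act(G,\rho)$ be the image of $\Ex(G,\rho)$ in the set of based homotopy classes of maps $BG\to X_2$. By obstruction theory, $\Act(G,\rho)$ is empty or contained in a torsor over $H^2(G,A)$, compatibly with restriction to subgroups. Each fiber of $\Ex(G,\rho)\to\Act(G,\rho)$ is an orbit of $H^3(G,k^*)$. The stabilizers are images of the fundamental group of the space of based maps $BG\to X_2$, which is $Z^1(G,A)$. Consequently
\begin{equation}\label{torsors}
|\Ex(G,\rho)|\ \le\ |\Act(G,\rho)|\,|H^3(G,k^*)|\ \le\ |A|^{\lambda(|G|)}\,|\Ex(G,\rho)|.
\end{equation}

\section{\'Etale algebras and Morita classes}\label{etale}

The next lemma is the counterpart for algebras of \cite[Lemma 2.4 and Proposition 2.5]{N1}.

\begin{lemma}\label{support}
Let $\E\cong\Rep G$ be a Tannakian subcategory of a non-degenerate braided fusion category $\B$. Let $R$ be a connected \'etale algebra in $\B$ with $R\cap\E'=\uno$, and let $F(R)=\bigoplus_{g\in G}S_g$ be the decomposition into homogeneous components. Then $K=\{g\in G:\,S_g\ne0\}$ is a normal subgroup of $G$. For all $g,h\in K$, the object $S_g$ is invertible and the multiplication $S_g\otimes S_h\to S_{gh}$ is an isomorphism.
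\end{lemma}

\begin{proof}
We have $S_e=F(R\cap\E')=\uno$. Since $F$ is a tensor functor, fact (a) shows that the multiplication maps $S_g\otimes S_{g^{-1}}\to\uno$ are non-degenerate pairings.

Let $g\in K$. Write $X=S_g$ and $Y=S_{g^{-1}}$, and let $\mu:X\otimes Y\to\uno$ and $\nu:Y\otimes X\to\uno$ be the multiplications. Then $Y\neq0$, and there is a morphism $c:\uno\to X\otimes Y$ such that $(\nu\otimes\id_Y)(\id_Y\otimes c)=\id_Y$. Associativity says that $\id_X\otimes\nu=\mu\otimes\id_X$. Therefore
\begin{align*}
\id_{X\otimes Y}&=(\id_X\otimes\nu\otimes\id_Y)(\id_{X\otimes Y}\otimes c)\\
&=(\mu\otimes\id_{X\otimes Y})(\id_{X\otimes Y}\otimes c)=c\,\mu .
\end{align*}
Thus $\mu$ is an isomorphism and $X$ is invertible.

For $g,h\in K$, the product $S_{g^{-1}}\otimes S_g\otimes S_h\to S_h$ is now an isomorphism. By associativity, the map $S_g\otimes S_h\to S_{gh}$ is nonzero. Hence $gh\in K$ and this map is an isomorphism. Finally, $K$ is normal because $F(R)$ is $G$-equivariant.
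\end{proof}

We now decompose an arbitrary connected \'etale algebra in three stages. For $\B=\Z(\Rep G)$, such a decomposition underlies Davydov's classification \cite{davydov}.

\begin{theorem}\label{count-etale}
A non-degenerate weakly group-theoretical braided fusion category $\B$ of dimension $N$ has at most $N^{O(\lambda(N))}$ isomorphism classes of connected \'etale algebras.
\end{theorem}

\begin{proof}
Assume that $N>1$. Since $\B$ is a full subcategory of $\B\boxtimes\I_0$, Lemma \ref{ising} allows us to suppose that $\B_G^0=\C(A,q)$ for a Tannakian subcategory $\E\cong\Rep G$. Put $\lambda=\lambda(N)$.

An equivariant structure on an algebra $S\in\B_G$ is determined by the algebra isomorphisms ${}^gS\to S$ attached to a set of generators of $G$. Hence, up to isomorphism,
\begin{equation}\label{equivariant}
\text{at most $|\Aut S|^{\lambda}$ algebras $R\in\B$ satisfy $F(R)\cong S$.}
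\end{equation}

Let $R$ be a connected \'etale algebra in $\B$. By fact (c), it can be specified by giving first a subalgebra $R_1$ and then an algebra in $\B^0_{R_1}$. We shall do this twice.

\medbreak\emph{Step 1.} By (b) and (d), $R_1=R\cap\E$ is isomorphic to $k^{G/H}$, with at most $N^\lambda$ choices for $H$. The category $\B^0_{R_1}$ contains $\Rep H$, and the corresponding neutral component is again $\C(A,q)$. The subcategory $\Rep H$ consists of the $R_1$-modules whose underlying object lies in $\E$, so $R$ meets it only in the unit object $R_1$. Replacing $(\B,G)$ by $(\B^0_{R_1},H)$, we may assume that $R\cap\E=\uno$.

\medbreak\emph{Step 2.} Let $R_2=R\cap\E'$. The \'etale algebra $F(R_2)$ lies in $\C(A,q)$. It is connected, because $\Hom(\uno,F(R_2))\cong\Hom(k^G,R_2)\cong k$. By (e) and \eqref{equivariant}, there are at most $N^{2\lambda}$ possibilities for $R_2$.

Since $R_2\in\E'$ and $R_2\cap\E=\uno$, the functor $V\mapsto V\otimes R_2$ is a fully faithful braided functor $\E\to\B^0_{R_2}$. The double braiding of $V\otimes R_2$ with a local module $M$ is the double braiding of $V$ with $M$ in $\B$. So $M$ centralizes the image of $\E$ if and only if its underlying object lies in $\E'$. Replacing $\B$ by $\B^0_{R_2}$, we may therefore assume that $R\cap\E'=\uno$.

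\medbreak\emph{Step 3.} By Lemma \ref{support}, $S=F(R)$ is the direct sum of the elements of a group $\Gamma$ of invertible objects of $\B_G$, and $\Gamma$ is isomorphic to a subgroup of $G$. There are at most $N$ invertible objects in $\B_G$, so there are at most $N^\lambda$ choices for $\Gamma$.

All the components of the multiplication of $S$ are isomorphisms. Two such multiplications differ by a $2$-cocycle on $\Gamma$, and they give isomorphic algebras if this cocycle is a coboundary. This leaves at most $|H^2(\Gamma,k^*)|\le N^\lambda$ algebras $S$ for each $\Gamma$. Since $\Aut S=\Hom(\Gamma,k^*)$, each $S$ comes from at most $N^\lambda$ algebras $R$, by \eqref{equivariant}.

Altogether there are at most $N^{6\lambda}$ possibilities for $R$.
\end{proof}

\begin{corollary}\label{morita}
A weakly group-theoretical fusion category $\C$ of dimension $n$ has at most $n^{O(\lambda(n))}$ indecomposable module categories, up to equivalence. The same bound holds for the number of its fiber functors, up to isomorphism, and for the number of fusion categories in its Morita class, up to equivalence.
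\end{corollary}

\begin{proof}
The center $\Z(\C)$ is non-degenerate of dimension $n^2$, and it is weakly group-theoretical by \cite[Proposition 4.1]{ENO2}. The first statement follows from (f) and Theorem \ref{count-etale}. Fiber functors correspond to module categories of rank one, and the Morita class consists of the duals of $\C$ with respect to indecomposable module categories.
\end{proof}

\section{Groups of prime power order and their third cohomology}\label{pgroups}

In this section $p$ is a prime and all groups are finite $p$-groups. We write
$$b_i(Q)=\dim H^i(Q,\Fp),\qquad |H^3(Q,k^*)|=p^{h(Q)}.$$
Recall that $b_1(Q)$ is the minimal number of generators of $Q$.

\begin{lemma}\label{step}
Let $T$ be either a quotient of $Q$ by a central subgroup of order $p$, or a subgroup of $Q$ of index $p$. Then
$$b_2(Q)\le b_2(T)+b_1(T)+1,\qquad h(Q)\le h(T)+b_2(T)+b_1(T)+1.$$
\end{lemma}

\begin{proof}
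We bound the terms on the second page of the Lyndon-Hochschild-Serre spectral sequence. Let $C$ be cyclic of order $p$. Then $H^j(C,\Fp)\cong\Fp$ for all $j$, while $H^j(C,k^*)$ has order $p,1,p$ for $j=1,2,3$. This gives both inequalities when $T$ is a quotient.

If $T$ is a subgroup of index $p$, it is normal, and the terms are of the form $H^i(C,U)$ with $U=H^j(T,\Fp)$ or $U=H^j(T,k^*)$. Such a group is a subquotient of $U$, and it is killed by $p$ if $i>0$. For $j>0$, the finite $p$-group $H^j(T,k^*)$ has rank at most $b_j(T)$, since its $p$-torsion is a quotient of $H^j(T,\Fp)$. The inequalities follow.
\end{proof}

\begin{lemma}\label{h3}
Let $Q$ be a group of order $p^m$, and let $H$ be a subgroup of index $p^d$ which is generated by $s$ elements. Then $b_2(H)\le(m-d)(s+1)$ and
$$h(Q)\le \tfrac16 d^3+O\big((s+1)m^2\big).$$
\end{lemma}

\begin{proof}
Every quotient of $H$ has $b_1\le s$. Applying Lemma \ref{step} along a central series of $H$ with factors of order $p$, we get $b_2(H)\le(m-d)(s+1)$ and $h(H)\le (s+1)m^2$.

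Choose a chain $H=Q_0\subseteq Q_1\subseteq\dots\subseteq Q_d=Q$ with successive indices $p$. Then $b_1(Q_j)\le s+j$, and Lemma \ref{step} gives $b_2(Q_j)\le m(s+1)+j^2/2$. Using the lemma once more,
$$h(Q)\le h(H)+\sum_{j=0}^{d-1}\Big(m(s+1)+\frac{j^2}2+s+j+1\Big).$$
This is the required bound.
\end{proof}

Fix $m\geq1$ and put
$$t=\lceil m^{1/2}\rceil,\qquad \kappa=\lceil m^{3/4}\rceil,\qquad s=\lceil 4m^{3/4}\rceil.$$

\begin{definition}
A subgroup $H$ of a group $Q$ of order $p^m$ is \emph{saturated} if it is generated by $s$ elements and $|\langle H,Y\rangle:H|\le p^\kappa$ for every subset $Y\subseteq Q$ with at most $2t$ elements.
\end{definition}

Saturated subgroups exist. Start with $H=1$, and replace $H$ by $\langle H,Y\rangle$ as long as some $Y$ violates the inequality. The process stops after at most $m/\kappa$ steps, having used at most $2tm/\kappa\le s$ generators.

The idea of controlling commutators by a subgroup with few generators goes back to Sims \cite{sims}. We need a version which keeps track of the index of the subgroup.

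\begin{lemma}\label{encoding}
The number of isomorphism classes of groups of order $p^m$ having a saturated subgroup of index $p^d$ is at most $p^{d^2(m-d)/2+O(m^{11/4})}$.
\end{lemma}

\begin{proof}
Let $Q$ be such a group and let $H$ be the subgroup. The group $H$ is built by $m-d$ central extensions with kernel of order $p$, through groups generated by $s$ elements. By Lemma \ref{h3}, there are at most $p^{m(s+1)}$ choices at each stage. Hence there are at most $p^{O(m^{11/4})}$ choices for $H$ together with generators $x_1,\dots,x_s$. Fix one of them.

Take a chain $H=Q_0\subseteq\dots\subseteq Q_d=Q$ with successive indices $p$, and elements $y_j\in Q_j\setminus Q_{j-1}$. Each element of $Q$ is uniquely of the form $hy_1^{a_1}\cdots y_d^{a_d}$, with $h\in H$ and $0\le a_i<p$. This identifies the sets $Q_0\subseteq\dots\subseteq Q_d$ with a fixed chain of sets, and we count group laws on this chain.

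The law on $Q_j$ is determined by the law on $Q_{j-1}$ and the following elements of $Q_{j-1}$:
$$y_j^p,\qquad y_jx_ly_j^{-1}\quad(1\le l\le s),\qquad y_jy_iy_j^{-1}\quad(1\le i<j).$$
For all $j$ together, the first two kinds can be chosen in at most $p^{m^2(s+1)}=p^{O(m^{11/4})}$ ways.

To deal with the third kind, partition $\{1,\dots,d\}$ into at most $t$ blocks of size at most $t$. For each pair $\beta$ of blocks, not necessarily distinct, let $H_\beta$ be the subgroup generated by $H$ and the $y_i$ indexed by these blocks. Since $H$ is saturated, the chain
$$H=H_\beta\cap Q_0\subseteq H_\beta\cap Q_1\subseteq\dots\subseteq H_\beta\cap Q_d=H_\beta$$
has at most $\kappa$ proper steps, each of index $p$. Pick one new element at each proper step. After padding with the identity, this gives a list $Z_\beta$ of $\kappa$ elements such that $H_\beta\cap Q_j$ is generated by $H$ and $Z_\beta\cap Q_j$, for every $j$. There are at most $p^{m\kappa t^2}=p^{O(m^{11/4})}$ possibilities for the family of all these lists.

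Suppose that the lists and the law on $Q_{j-1}$ are known. Given $i<j$, let $\beta$ be the pair of blocks containing $i$ and $j$. Then the subgroup $H_\beta\cap Q_{j-1}$ is known. It contains $y_jy_iy_j^{-1}$ and has order at most $p^{m-d+\kappa}$. Proceeding by increasing $j$, we find at most $p^{(m-d+\kappa)d^2/2}$ choices for all the elements of the third kind. As $\kappa d^2=O(m^{11/4})$, the lemma follows.
\end{proof}

\begin{proposition}\label{weighted}
Let $Q$ run over the isomorphism classes of groups of order $p^m$. Then
$$\sum_Q|H^3(Q,k^*)|\le p^{m^3/6+O(m^{11/4})}.$$
\end{proposition}

\begin{proof}
Let $0\le d\le m$ and $e=m-d$. By Lemmas \ref{h3} and \ref{encoding}, the groups with a saturated subgroup of index $p^d$ contribute at most $p^{d^3/6+d^2e/2+O(m^{11/4})}$. Since $d^3+3d^2e\le(d+e)^3=m^3$, the result follows by summing over $d$.
\end{proof}

\section{Enumeration theorem}\label{enumeration}

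For a metric group $A$, we write $A_p$ for its $p$-primary component, which is an orthogonal direct summand. Metric groups without stable isotropic subgroups are studied in \cite{DGNO}; we prove what we need directly.

\begin{lemma}\label{anisotropic}
Let $\rho:G\to O(A,q)$ be an anisotropic action.
\begin{itemize}
\item[(i)] There is a $G$-stable subgroup $J$ with $|J|\le2$ and $J\subseteq J^\perp$, such that $J^\perp/J$ is a semisimple $G$-module.
\item[(ii)] If $G$ and $A$ are $p$-groups, then $|A|\le p^5$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Let $J$ be maximal among the $G$-stable subgroups with $J\subseteq J^\perp$. On $J$, the form $q$ is a homomorphism to $\{\pm1\}$. Its kernel is stable and isotropic, hence zero. Thus $|J|\le2$.

If $J\subseteq U\subseteq J^\perp$ is a stable subgroup, then $U\cap U^\perp=J$ by maximality. Comparing orders, we see that $U^\perp/J$ is a stable complement of $U/J$ in $J^\perp/J$.

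(ii) In this case $J^\perp/J$ is killed by $p$, and $G$ acts trivially on it. If $J=\{0,z\}$ with $z\ne0$, then $p=2$ and $q(x+z)=-q(x)$ for $x\in J^\perp$, so no element of $G$ sends $x$ to $x+z$. In all cases, therefore, $G$ acts trivially on $J^\perp$. It follows that $q(x)\ne1$ for every nonzero $x\in J^\perp$.

Let $T$ be the $p$-torsion subgroup of $J^\perp$. Its index is at most $|J|$. If $p$ is odd, $q|_T$ is a quadratic form over $\Fp$. If $p=2$, the same is true on the kernel of the homomorphism $x\mapsto q(x)^2$ from $T$ to $\{\pm1\}$. A quadratic form in three variables over $\Fp$ has a nontrivial zero, so $|T|\le p^3$. Hence $|A|=|J||J^\perp|\le|J|^2p^3\le p^5$.
\end{proof}

\begin{lemma}\label{few-actions}
Let $G$ be a finite group such that $|G|^2$ divides $N$. Up to isomorphism, there are at most $N^{O(\lambda(N))}$ metric groups $(A,q)$ of order $N/|G|^2$ endowed with an anisotropic action $\rho$ of $G$.
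\end{lemma}

\begin{proof}
Assume $N>1$ and put $\lambda=\lambda(N)$. There are at most $N$ choices for the abelian group $A$, and at most $N^\lambda$ choices for the bicharacter $b$. Given $b$, the form $q$ is determined up to a character of $A$. There are at most $N$ choices for the subgroup $J$ of Lemma \ref{anisotropic}. Let $W=J^\perp/J$.

For each prime $p$ there are at most $|G|$ simple $\Fp G$-modules. Hence there are at most $(|G|+1)^\lambda$ isomorphism classes of semisimple $G$-modules of order $|W|$. Each class accounts for at most $|\Aut W|\le N^\lambda$ actions on $W$.

Fix the action on $W$. For $g\in G$, there are at most $|\Hom(W,J)|\le N$ possibilities for the restriction of $\rho(g)$ to $J^\perp$. Since $J^\perp$ has index at most $2$, each of them extends to $A$ in at most $N$ ways. As $G$ is generated by $\lambda$ elements, at most $N^{2\lambda}$ possibilities remain for $\rho$.
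\end{proof}

\begin{lemma}\label{sylow}
Let $\rho:G\to O(A,q)$ be an action, and let $G_p$ be a Sylow $p$-subgroup of $G$ for each prime $p$. Then
$$|\Ex(G,\rho)|\le|A|^{\lambda(|G|)}\prod_p|\Ex(G_p,\rho|_{G_p})|.$$
\end{lemma}

\begin{proof}
Restriction to the Sylow subgroups is injective on $H^3(G,k^*)$ and on $H^2(G,A)$, and hence also on $\Act(G,\rho)$. Apply the first inequality of \eqref{torsors} to $G$ and the second one to each $G_p$.
\end{proof}

An anisotropic action of $G$ need not be anisotropic for $G_p$, and this lets us de-equivariantize further. For a $p$-group $P$ and an integer $M\geq1$, put
$$w_M(P)=\sum_{Q}\ \sum_{\pi}\ |H^3(Q,k^*)|.$$
Here $Q$ runs over representatives of the isomorphism classes of $p$-groups with $|Q|^2\le p^M$, and $\pi$ runs over the surjective homomorphisms $Q\to P$.

\begin{proposition}\label{local}
Let $P$ be a $p$-group and let $\rho:P\to O(A,q)$ be an action on any metric group. Suppose that $|P|^2|A_p|=p^M$ with $M\ge1$. Then
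$$|\Ex(P,\rho)|\le p^{6M^2}w_M(P).$$
\end{proposition}

\begin{proof}
Fix a maximal $P$-stable isotropic subgroup $L$ of $A_p$. Let $\overline A=L^\perp/L$, the orthogonal complement being taken in $A$, and let $\overline\rho$ be the induced action of $P$. The action on $\overline A_p$ is anisotropic, so $|\overline A_p|\le p^5$ by Lemma \ref{anisotropic}.

Let $\D\in\Ex(P,\rho)$ and $\B=\D^P$. As explained in Subsection \ref{tannakian}, $L$ determines a Tannakian subcategory $\Rep Q\subseteq\B$ and a surjection $\pi:Q\to P$, with $|Q|^2=|P|^2|L|^2\le p^M$. We identify $Q$ with the representative of its isomorphism class. Then $\B_Q$ is a $Q$-crossed extension of $\C(\overline A,q)$ inducing $\overline\rho\pi$. We attach to $\D$ the triple
$$(Q,\ \pi,\ \B_Q),\qquad \B_Q\in\Ex(Q,\overline\rho\pi).$$

Suppose that $\D_1$ and $\D_2$ give the same triple. Equivariantizing by $Q$, we get a braided equivalence $\D_1^P\cong\D_2^P$ compatible with the embeddings of $\Rep Q$, and hence with those of $\Rep P$. It induces an equivalence of braided $P$-crossed categories $\D_1\cong\D_2$ which commutes with the restriction functors from the $Q$-crossed categories.

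On neutral components, this equivalence is an element $\varphi\in O(A,q)$. By \eqref{restriction}, $\varphi(x)\in x+L$ for all $x\in L^\perp$. In particular, $\varphi$ fixes every element of order prime to $p$. So $\D_2$ is obtained from $\D_1$ by changing the identification of the neutral component by an automorphism of $A_p$. Thus each triple arises from at most $|\Aut A_p|\le p^{M^2}$ elements of $\Ex(P,\rho)$.

It remains to count the triples. We have $H^2(Q,\overline A)=H^2(Q,\overline A_p)$, and the $Q$-module $\overline A_p$ has at most five composition factors, all trivial. Moreover, $b_2(Q)\le M^2$, by Lemma \ref{h3} applied with $H=Q$. Therefore \eqref{torsors} gives
$$|\Ex(Q,\overline\rho\pi)|\le|H^2(Q,\overline A)|\,|H^3(Q,k^*)|\le p^{5M^2}|H^3(Q,k^*)|.$$
Summing over $(Q,\pi)$ proves the proposition.
\end{proof}

Let $f_{\mathrm{Mor}}(n)$ be the number of Morita classes of weakly group-theoretical fusion categories of dimension $n$. Let $f_{\mathrm{nd}}(n)$ be the number of braided equivalence classes of non-degenerate weakly group-theoretical braided fusion categories of dimension $n$.

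\begin{theorem}[Enumeration theorem for weakly group-theoretical fusion categories]\label{main}
For all $n\ge2$,
\begin{align*}
\log f(n)&=\tfrac16\,\Phi(n)+O(\varepsilon(n)),\\
\log f_{\mathrm{Mor}}(n)&=\tfrac16\,\Phi(n)+O(\varepsilon(n)),\\
\log f_{\mathrm{nd}}(n)&=\tfrac1{48}\,\Phi(n)+O(\varepsilon(n)).
\end{align*}
\end{theorem}

\begin{proof}
We begin with the upper bounds. Let $N=\prod_pp^{M_p}\ge2$, and let $f_0(N)$ be the number of non-degenerate braided fusion categories of dimension $N$ with pointed core. Each of them is of the form $\D^G$, where $\D\in\Ex(G,\rho)$, the action $\rho:G\to O(A,q)$ is anisotropic, and $|G|^2|A|=N$. By Lemmas \ref{few-actions} and \ref{sylow} and Proposition \ref{local},
$$f_0(N)\le N^{O(\lambda(N))}\sum_G\ \prod_{p\mid N}w_{M_p}(G_p),$$
where $G$ runs over the groups such that $|G|^2$ divides $N$. Each summand depends only on the Sylow subgroups of $G$. Hence Theorem \ref{pyber} gives
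\begin{equation}\label{product}
f_0(N)\le N^{O(\lambda(N))}\prod_{p\mid N}\ \sum_Pw_{M_p}(P),
\end{equation}
the inner sum being over isomorphism classes of $p$-groups.

A surjection $Q\to P$ is determined by its kernel up to an automorphism of $P$. So a group $Q$ of order $p^j$ has at most $p^{2j^2}$ surjections onto all the groups $P$ together. By Proposition \ref{weighted},
$$\sum_Pw_M(P)\le\sum_{0\le j\le M/2}p^{2j^2}\,p^{j^3/6+O(j^{11/4})}\le p^{M^3/48+O(M^{11/4})}.$$
Substituting in \eqref{product}, we obtain $\log f_0(N)\le\frac1{48}\Phi(N)+O(\varepsilon(N))$.

\medbreak A non-degenerate category $\B$ of dimension $N$ is the centralizer of $\I_0$ in $\B\boxtimes\I_0$, and $\I_0$ is generated by one of the at most $4N$ simple objects of $\B\boxtimes\I_0$. Thus Lemma \ref{ising} gives $f_{\mathrm{nd}}(N)\le f_0(N)+4Nf_0(4N)$. Both $\Phi(4N)-\Phi(N)$ and $\varepsilon(4N)$ are $O(\varepsilon(N))$. This proves the upper bound for $f_{\mathrm{nd}}$.

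The Morita class of a fusion category is determined by its center \cite[Theorem 3.1]{ENO2}. Together with Corollary \ref{morita}, this yields
\begin{equation}\label{compare}
f_{\mathrm{Mor}}(n)\le f_{\mathrm{nd}}(n^2),\qquad f_{\mathrm{Mor}}(n)\le f(n)\le n^{O(\lambda(n))}f_{\mathrm{Mor}}(n).
\end{equation}
Since $\Phi(n^2)=8\Phi(n)$ and $\varepsilon(n^2)=O(\varepsilon(n))$, the other two upper bounds follow.

\medbreak We turn to the lower bounds. Let $E_n=\prod_p(\mathbb Z/p)^{m_p}$. By the K\"unneth formula,
\begin{equation}\label{kunneth}
|H^3(E_n,k^*)|=\prod_pp^{\binom{m_p}1+\binom{m_p}2+\binom{m_p}3}=\prod_pp^{(m_p^3+5m_p)/6}.
\end{equation}
Two pointed categories $\vect_{E_n}^\omega$ are equivalent only if their classes $\omega\in H^3(E_n,k^*)$ lie in the same orbit of $\Aut E_n$. Hence $\log f(n)\ge\frac16\Phi(n)-\lambda(n)\log n$. The lower bound for $f_{\mathrm{Mor}}$ now follows from \eqref{compare}.

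Finally, write $N=u^2v$ with $v$ square-free, and fix a cyclic metric group $(V,q)$ of order $v$. For a fusion category $\C$ of dimension $u$, the center $\Z(\C)$ is the centralizer of a single invertible object in $\Z(\C)\boxtimes\C(V,q)$. Therefore $f_{\mathrm{nd}}(N)\ge f_{\mathrm{Mor}}(u)/N$. As $8\Phi(u)=\Phi(N)+O(\varepsilon(N))$, this gives the remaining lower bound.
\end{proof}

\section{Consequences of the enumeration theorem}\label{consequences}

\subsection{Prime power dimension and bounded dimension}
Fusion categories of dimension $p^aq^b$ are solvable \cite[Theorem 1.6]{ENO2}, so in these dimensions Theorem \ref{main} counts all of them. For prime powers it takes the following form.

\begin{corollary}\label{prime-power}
Uniformly in the prime $p$, there are $p^{m^3/6+O(m^{11/4})}$ fusion categories, and $p^{m^3/48+O(m^{11/4})}$ non-degenerate braided fusion categories, of dimension $p^m$. \qed
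\end{corollary}

The lower bound for $f(n)$ was obtained from pointed categories. Hence the first formula also counts integral fusion categories, that is, semisimple quasi-Hopf algebras up to twist equivalence.

\begin{corollary}\label{bounded}
The number of weakly group-theoretical fusion categories of dimension at most $x\ge2$ is $2^{(\log x)^3/6+O((\log x)^{11/4})}$.
\end{corollary}

\begin{proof}
For the upper bound, use $\Phi(n)\le(\log n)^3$ and $\varepsilon(n)\le2(\log n)^{11/4}$. For the lower bound, take $n=2^{\lfloor\log x\rfloor}$.
\end{proof}

\subsection{Effective Ocneanu rigidity}
For a fusion category $\C$, let $\nu(\C)$ be the sum of the multiplicities $\dim\Hom(Z,X\otimes Y)$ over all triples of isomorphism classes of simple objects.

\begin{corollary}
There are at most $2^{O((\log x)^3)}$ weakly group-theoretical fusion categories $\C$ with $\nu(\C)\le x$. The exponent $3$ cannot be lowered, even if one counts only categories with the same fusion rules.
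\end{corollary}

\begin{proof}
The dimension of a simple object is at most the sum of the entries of its fusion matrix. Hence $\FPdim\C\le\nu(\C)^2$, and Corollary \ref{bounded} applies. On the other hand, the fusion rules of the group $(\mathbb Z/2)^m$ have $\nu=4^m$. By \eqref{kunneth}, they have at least $2^{m^3/6-m^2}$ inequivalent categorifications.
\end{proof}

\subsection{Semisimple Hopf algebras}
Let $f_{\mathrm{Hopf}}(n)$ be the number of isomorphism classes of semisimple Hopf algebras $H$ of dimension $n$ such that $\Rep H$ is weakly group-theoretical. The last condition is automatic for $n=p^aq^b$.

\begin{corollary}\label{hopf}
For all $n\ge2$,
$$\tfrac18\,\Phi(n)-O(\lambda(n)\log n)\ \le\ \log f_{\mathrm{Hopf}}(n)\ \le\ \tfrac16\,\Phi(n)+O(\varepsilon(n)).$$
\end{corollary}

\begin{proof}
A Hopf algebra $H$ is recovered from $\Rep H$ and its fiber functor. So the upper bound follows from Theorem \ref{main} and Corollary \ref{morita}.

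For the lower bound, write $E_n=U\times W$, where $U_p$ has rank $\lfloor m_p/2\rfloor$ for each $p$. By \eqref{kunneth}, the number of classes $\omega\in H^3(E_n,k^*)$ which are trivial on both $U$ and $W$ is at least
$$\prod_pp^{m_p\lfloor m_p/2\rfloor\lceil m_p/2\rceil/2}\ \ge\ \prod_pp^{(m_p^3-m_p)/8}.$$
For such a class, $U$ and $W$ define module categories over $\vect^\omega_{E_n}$. There is only one $(U,W)$-double coset, and $U\cap W$ is trivial, so the category of module functors between them has rank one \cite{ostrik}. Therefore the dual of $\vect^\omega_{E_n}$ with respect to the first module category has a fiber functor. It is thus the representation category of a semisimple Hopf algebra of dimension $n$.

By Corollary \ref{morita} and the bound on $|\Aut E_n|$, at most $n^{O(\lambda(n))}$ classes $\omega$ lead to the same Morita class. This proves the lower bound.
\end{proof}

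\begin{corollary}
Among the semisimple Hopf algebras $H$ of dimension $p^m$, the proportion of those for which $\Rep H$ is Morita equivalent to $\Rep G$ for some group $G$ tends to zero as $m\to\infty$, uniformly in $p$. These include all the Hopf algebras obtained from group algebras by repeated twisting and duality.
\end{corollary}

\begin{proof}
Twisting and duality preserve the Morita class of $\Rep H$. By Sims's theorem and Corollary \ref{morita}, there are at most $p^{2m^3/27+O(m^{8/3})}$ Hopf algebras of the kind considered. Since $\frac2{27}<\frac18$, the claim follows from Corollary \ref{hopf}.
\end{proof}

\begin{remark}
The upper bound in Corollary \ref{hopf} makes no use of the restrictions that a fiber functor imposes on a Morita class. We expect $\frac18$ to be the correct constant, but we have not proved this.
\end{remark}

\begin{thebibliography}{DMNO}

\bibitem[AIM]{AIM} \emph{Classifying fusion categories}, problem list of the workshop held at the American Institute of Mathematics, 2012.

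\bibitem[Bl]{blanchard} \'E. Blanchard, \emph{On finiteness of the $N$-dimensional Hopf $C^*$-algebras}, in: Operator theoretical methods (Timi\c soara, 1998), Theta Foundation, Bucharest, 2000.

\bibitem[BNV]{BNV} S. R. Blackburn, P. M. Neumann and G. Venkataraman, \emph{Enumeration of finite groups}, Cambridge Tracts in Mathematics \textbf{173}, Cambridge University Press, 2007.

\bibitem[BNRW]{BNRW} P. Bruillard, S.-H. Ng, E. Rowell and Z. Wang, \emph{Rank-finiteness for modular categories}, J. Amer. Math. Soc. \textbf{29} (2016), 857--881.

\bibitem[D]{davydov} A. Davydov, \emph{Modular invariants for group-theoretical modular data. I}, J. Algebra \textbf{323} (2010), 1321--1348.

\bibitem[DMNO]{DMNO} A. Davydov, M. M\"uger, D. Nikshych and V. Ostrik, \emph{The Witt group of non-degenerate braided fusion categories}, J. Reine Angew. Math. \textbf{677} (2013), 135--177.

\bibitem[DN]{DN} A. Davydov and D. Nikshych, \emph{Braided Picard groups and graded extensions of braided tensor categories}, Selecta Math. (N.S.) \textbf{27} (2021), Paper No. 65.

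\bibitem[DNO]{DNO} A. Davydov, D. Nikshych and V. Ostrik, \emph{On the structure of the Witt group of braided fusion categories}, Selecta Math. (N.S.) \textbf{19} (2013), 237--269.

\bibitem[DGNO]{DGNO} V. Drinfeld, S. Gelaki, D. Nikshych and V. Ostrik, \emph{On braided fusion categories I}, Selecta Math. (N.S.) \textbf{16} (2010), 1--119.

\bibitem[ENO1]{ENO} P. Etingof, D. Nikshych and V. Ostrik, \emph{On fusion categories}, Ann. of Math. (2) \textbf{162} (2005), 581--642.

\bibitem[ENO2]{ENO2} P. Etingof, D. Nikshych and V. Ostrik, \emph{Weakly group-theoretical and solvable fusion categories}, Adv. Math. \textbf{226} (2011), 176--205.

\bibitem[ENO3]{ENO3} P. Etingof, D. Nikshych and V. Ostrik, \emph{Fusion categories and homotopy theory}, with an appendix by E. Meir, Quantum Topol. \textbf{1} (2010), 209--273.

\bibitem[H]{higman} G. Higman, \emph{Enumerating $p$-groups. I: Inequalities}, Proc. London Math. Soc. (3) \textbf{10} (1960), 24--30.

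\bibitem[MS]{MS} M. Mignard and P. Schauenburg, \emph{Morita equivalence of pointed fusion categories of small rank}, arXiv:1708.06538.

\bibitem[N1]{N1} S. Natale, \emph{A Jordan-H\"older theorem for weakly group-theoretical fusion categories}, Math. Z. \textbf{283} (2016), 367--379; arXiv:1506.00250.

\bibitem[N2]{N2} S. Natale, \emph{The core of a weakly group-theoretical braided fusion category}, Internat. J. Math. \textbf{29} (2018), 1850012.

\bibitem[O]{ostrik} V. Ostrik, \emph{Module categories over the Drinfeld double of a finite group}, Int. Math. Res. Not. \textbf{2003}, no. 27, 1507--1520.

\bibitem[P]{pyber} L. Pyber, \emph{Enumerating finite groups of given order}, Ann. of Math. (2) \textbf{137} (1993), 203--220.

\bibitem[Si]{sims} C. C. Sims, \emph{Enumerating $p$-groups}, Proc. London Math. Soc. (3) \textbf{15} (1965), 151--166.

\bibitem[St]{stefan} D. \c Stefan, \emph{The set of types of $n$-dimensional semisimple and cosemisimple Hopf algebras is finite}, J. Algebra \textbf{193} (1997), 571--580.

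\end{thebibliography}

\end{document}
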